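\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\co}{\colon\thinspace}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\Reg}{\mathcal{U}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Counting homologically minimizing geodesics]{Counting homologically minimizing geodesics\\ on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $X$ be a closed oriented hyperbolic surface of genus $g$. Let $N_X(T)$ be the number of closed geodesics of length at most $T$ which minimize length in their homology class. For $X$ in an open subset of full measure of Teichm\"uller space, $N_X(T)$ is asymptotic to $CT^{2k}$, with $k$ an integer between $1$ and $g$. Each value of $k$ occurs on a non-empty open set. So the growth need not be quadratic, which answers a question of Massart and Parlier.
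\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
We count the closed geodesics of a hyperbolic surface which are at least as short as any multicurve in the same homology class. They are the periodic orbits contained in the Mather sets of the geodesic flow (\cite{Mather91}). They are simple, so by \cite{Mirzakhani} the number $N(T)$ of those with length at most $T$ is $O(T^{6g-6})$. There are only $O(T^{2g})$ homology classes available, and many of them are minimized by disconnected multicurves.

The problem of finding the growth of $N(T)$ was studied by Massart and Parlier \cite{MP}, who asked whether it is always quadratic. The closest earlier results are the following:
\begin{itemize}
\item the growth is quadratic on a hyperbolic punctured torus (\cite{MR})
\item it is quadratic on surfaces of any genus which are made of one-holed tori joined by long necks (\cite{MP})
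\item it is less than quadratic on some flat surfaces with cone points (\cite{Montealegre})
\item on a closed orientable surface, each rational point of the unit sphere of the stable norm lies in a flat of dimension at least $g-1$ (\cite{gafa}), which suggests that connected minimizers are scarce.
\end{itemize}
To our knowledge no closed hyperbolic surface was known to have faster than quadratic growth. We find the asymptotics of $N(T)$ for almost every hyperbolic metric, in every genus. The exponent depends on the metric, and its possible values are exactly $2,4,\ldots,2g$.

The method comes from Massart's comparison of Aubry and Mather sets \cite{source}. There a rational class $h$ is replaced with $nh+h'$. As $n$ grows the minimizers converge to a chain of periodic and heteroclinic orbits, attached to a limit cohomology class, and the Graph Theorem forbids other orbits to cross this chain. We take such limits along all sequences of homology classes. Each limit is a lamination, which confines the nearby minimizers to a train track. For almost every metric the weights on this track are determined by homology, and this turns our problem into a lattice point count. The examples with a prescribed exponent come from the sequence $nh+h'$ itself.

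\subsection{Definitions and precise statements}
Let
\begin{itemize}
\item $M$ be a closed oriented surface of genus $g\geq 2$
\item $\Teich$ be its Teichm\"uller space, which has dimension $6g-6$
\item $X\in\Teich$ be a hyperbolic metric, and $\ell_X$ its length function.
\end{itemize}
Convergent sequences in $\Teich$ are always represented by smoothly convergent metrics.

The stable norm $\|h\|_X$ of $h\in H_1(M,\R)$ is the infimum of $\sum|r_i|\ell_X(\gamma_i)$ over the real cycles $\sum r_i\gamma_i$ in the class $h$. A primitive, oriented, closed geodesic $\gamma$ is called minimizing if $\ell_X(\gamma)=\|[\gamma]\|_X$. We set
\[
N_X(T):=\#\{\gamma \mbox{ minimizing}\co \ell_X(\gamma)\leq T\}.
\]
More generally, a minimizer of $h$ is a finite measure on the unit tangent bundle, invariant under the geodesic flow, with homology class $h$ and total mass $\|h\|_X$.

A calibration of class $c\in H^1(M,\R)$ is a $1$-Lipschitz function $u$ on the universal cover of $X$ such that $u\circ a-u=\langle c,[a]\rangle$ for every deck transformation $a$. Its class satisfies $\langle c,h\rangle\leq\|h\|_X$ for all $h$. An oriented complete geodesic is calibrated by $u$ if $u$ increases at unit speed along its lifts. The next statement gathers classical facts (\cite{Mather91}, \cite{Fathi}; see also \cite{DU} for hyperbolic surfaces).

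\begin{proposition}\label{classical}
Let $h$ be a non-zero homology class.
\begin{enumerate}
\item There exist a minimizer of $h$, and a calibration whose class $c$ satisfies $\langle c,h\rangle=\|h\|_X$.
\item Any such calibration calibrates the support of any minimizer of $h$. Conversely, an invariant measure whose support is calibrated by some calibration is a minimizer of its class.
\item (Graph Theorem) Two unit vectors which are calibrated by the same $u$, and have nearby base points, are close, uniformly in $X$ and $u$. In particular the geodesics calibrated by $u$ are simple and pairwise disjoint.
\end{enumerate}
\end{proposition}

So a minimizer is an oriented measured geodesic lamination, and its mass is its length. We call calibrated lamination any non-empty closed union of geodesics calibrated by one and the same $u$. By Ascoli's theorem, if $X_n\to X$ and $\lambda_n$ is calibrated for $X_n$, then any Hausdorff limit of $\lambda_n$ in the tangent bundle is calibrated for $X$.

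We say $X$ is \emph{regular} if no calibrated lamination disconnects $M$, and we denote by $\Reg$ the set of regular metrics. Our main result is the following.

\begin{theorem}\label{principal}
The set $\Reg$ is open in $\Teich$, and its complement has Hausdorff dimension at most $6g-7$. Furthermore
\begin{itemize}
\item for each $X\in\Reg$ there exist $k(X)\in\{1,\ldots,g\}$ and $C(X)>0$ such that
\[
N_X(T)\sim C(X)\,T^{2k(X)}\quad\mbox{as } T\to\infty
\]
\item on each connected component of $\Reg$, $k$ is constant and $C$ is continuous
\item the function $k$ takes each of the values $1,\ldots,g$.
\end{itemize}
\end{theorem}

We make no claim about the asymptotics at irregular metrics. The count rests on a description of all minimizers by a finite amount of data.

\begin{theorem}\label{structure}
Assume $X$ is regular. Then
\begin{enumerate}
\item each class $h$ has a unique minimizer $s_X(h)$, which is a multicurve with integer multiplicities when $h$ is an integer class
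\item as an oriented measured lamination up to isotopy, $s_X(h)$ only depends on $h$ and on the component of $\Reg$ which contains $X$
\item $H_1(M,\R)$ is a finite union of closed rational polyhedral cones with non-empty interior, on each of which $s_X(h)$ is carried by a fixed oriented train track, with weights linear in $h$.
\end{enumerate}
\end{theorem}

By the first point, for a regular metric it makes no difference whether one minimizes among real cycles or among multicurves, nor whether one counts geodesics or their homology classes.

The paper is arranged as follows. Section \ref{sec_local} deals with the train tracks which approximate a calibrated lamination. In Section \ref{sec_main} we cover all minimizers with finitely many of these tracks, and deduce Theorem \ref{structure} and the asymptotic formula. Section \ref{sec_examples} shows that each exponent occurs. The bound on the dimension of $\Teich\setminus\Reg$ is proved in Appendix \ref{app_irregular}. Appendix \ref{app_iet} states the result of Delecroix, Goujard, Zograf and Zorich on interval exchanges which we use for the count.

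\section{Local structure near a calibrated lamination}\label{sec_local}
\subsection{Train tracks}
Let $\lambda$ be a lamination calibrated by $u$. If $a$ is a lifted leaf and $x=a(0)$, then for all $y$
\[
1-d(y,a(1))\leq u(y)-u(x)\leq d(y,a(-1))-1.
\]
So $u$ has gradient $\dot a(0)$ at $x$, with a uniformly quadratic remainder. Smoothing $du$, we get a smooth closed one-form $\eta$ on $M$ which is positive along the leaves of $\lambda$.

We recall the usual approximation of $\lambda$ by train tracks (\cite{Notes}, Chapter 8, and \cite{PH}). The set $M\setminus\lambda$ has finitely many components. Each has area at least $\pi$, and finitely many spikes, that is, ends bounded by two asymptotic leaves. For small $\epsilon$ the closed $\epsilon$-neighborhood $N=N_\epsilon$ of $\lambda$ is a subsurface, such that
\begin{itemize}
\item $\partial N$ has one corner, called a cusp, in each spike
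\item each component of $M\setminus\lambda$ contains exactly one component of $M\setminus N$
\item the inclusion $N_{\epsilon'}\subset N_\epsilon$ is a homotopy equivalence for $\epsilon'<\epsilon$
\item the kernel of $\eta$ foliates $N$ by arcs, called ties.
\end{itemize}
The area of $N_\epsilon$ tends to zero with $\epsilon$. Collapsing the ties yields a train track $\tau$, oriented by $\eta$. We call it a track of $\lambda$.

A weight on $\tau$ is a $1$-cycle of the oriented graph $\tau$ with non-negative coefficients. It is called positive if no coefficient vanishes. The weights form a rational polyhedral cone $W(\tau)\subset H_1(\tau,\R)$. We use the following standard facts (\cite{PH}, \cite{FLP}).
\begin{itemize}
\item[(T1)] A weight $w$ defines an oriented measured lamination $\mu_\tau(w)$, homologous to $w$ and continuous in $w$. Integer weights give multicurves with integer multiplicities.
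\item[(T2)] An oriented measured lamination, geodesic for any hyperbolic metric, which lies in $N$ and along which $\eta$ is positive, equals $\mu_\tau(w)$ for some $w$. We say it is carried by $\tau$.
\item[(T3)] The geometric intersection number of $\mu_\tau(w)$ with a given simple closed curve is a piecewise linear function of $w$, with finitely many pieces, all defined over $\Q$. There is a finite set of curves whose intersection numbers determine any unoriented measured lamination.
\end{itemize}
Note that (T2) applies as soon as the tangent vectors of the lamination are close enough to those of $\lambda$.

\begin{lemma}\label{injective}
If $M\setminus\lambda$ is connected, then the map $H_1(\tau,\Z)\to H_1(M,\Z)$ is injective, and its cokernel is torsion-free.
\end{lemma}
\proof
Consider the exact sequence, with integer coefficients,
\[
H_2(M)\to H_2(M,N)\to H_1(N)\to H_1(M)\to H_1(M,N).
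\]
By duality $H_2(M,N)=H^0(M\setminus N)=\Z$, and the first map is onto. The group $H_1(M,N)=H^1(M\setminus N)$ has no torsion.
\qed

\begin{lemma}\label{open}
The set $\Reg$ is open.
\end{lemma}
\proof
Assume $X_n\to X\in\Reg$, and $\lambda_n$ is a calibrated lamination of $X_n$ which disconnects $M$. We may assume $\lambda_n$ converges to a calibrated lamination $\lambda$ of $X$. Take a neighborhood $N$ of $\lambda$ as above, with area less than $1$. For large $n$ the connected set $M\setminus N$ is disjoint from $\lambda_n$. It meets every component of $M\setminus\lambda_n$, since these have $X_n$-area at least $\pi$. So $M\setminus\lambda_n$ is connected, a contradiction.
\qed

\subsection{Connections}
A vector in a real vector space with a given lattice is called totally irrational if its coordinates in a basis of the lattice are linearly independent over $\Q$. We say a component $\tau'$ of $\tau$ is symplectic if the intersection form is non-degenerate on $H_1(\tau',\R)$. This means that the corresponding component $N'$ of $N$ has a single boundary circle.

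Given a positive weight $w$ on $\tau'$, we view $N'$ as a union of bands, one for each branch, with the widths prescribed by $w$. The bands are foliated by leaves positively transverse to the ties. At each cusp two bands either merge or split. A connection is a leaf segment which runs through the interior of $N'$ from a merging cusp to a splitting cusp.

\begin{lemma}\label{connection}
Let $\lambda$ be a calibrated lamination. If $\epsilon$ is small enough, then no positive, totally irrational weight on a symplectic component of $\tau$ has a connection.
\end{lemma}
\proof
Fix a small $\epsilon_0$, take $\epsilon<\epsilon_0$, and let $N'_0$ be the component of $N_{\epsilon_0}$ which contains $N'$. Assume $w$ has a connection. We close it up into a loop $\beta$ in $N'_0$, made of four arcs:
\begin{itemize}
\item an arc which goes down a spike, from $\partial N'_0$ to the merging cusp
\item the connection
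\item an arc which goes up a spike, from the splitting cusp to $\partial N'_0$
\item an arc of the circle $\partial N'_0$.
\end{itemize}
The first and third arcs follow leaves of $\lambda$ in the positive direction, for a time which tends to infinity as $\epsilon\to0$. So the integrals of $\eta$ over them tend to $+\infty$. The integral over the connection is positive, because the ties are tangent to $\ker\eta$. The integral over the last arc is bounded independently of $\epsilon$ and $w$. Thus if $\epsilon$ is small enough, independently of $w$, we have $\int_\beta\eta>0$. Hence $[\beta]$ is a non-zero element of $H_1(N'_0,\Z)=H_1(\tau',\Z)$.

Since $\tau'$ is symplectic and $w$ is totally irrational, the algebraic intersection of $[\beta]$ with $w$ is not zero. This is absurd, because $\beta$ crosses no leaf.
\qed

From now on all tracks are chosen so that Lemma \ref{connection} holds.

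\begin{lemma}\label{density}
Let
\begin{itemize}
\item $\tau'$ be a symplectic component of a track of a calibrated lamination
\item $2k$ be the dimension of $H_1(\tau',\R)$.
\end{itemize}
Assume $\tau'$ has a positive weight. Then $\mu_{\tau'}(w)$ is minimal, hence connected, for each totally irrational weight $w$. Besides, there is a positive, bounded, locally constant function $p$, defined on an open subset of full measure of $W(\tau')$, with the following property. For any bounded Jordan measurable set $B\subset W(\tau')$, the number of integer weights $w\in TB$ such that $\mu_{\tau'}(w)$ is a single curve with multiplicity one is
\[
T^{2k}\int_Bp(w)\,dw+o(T^{2k}).
\]
\end{lemma}
Here and below, Lebesgue measure is normalized by the integer lattice.
\proof
The coefficient of a branch is a non-zero integer linear form on $H_1(\tau',\R)$. So a totally irrational weight $w$ is positive, and by Lemma \ref{connection} it has no connection. Collapsing $\partial N'$ to a point, we get an oriented measured foliation on a closed surface of genus $k$, with one singular (or marked) point and no saddle connection. Every infinite half-leaf of such a foliation is dense (\cite{Keane}, \cite{FLP}). This proves the first statement.

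Take a tie $J$ in the middle of a branch. Slit $N'$ along the leaf issued from each cusp, forward from the merging cusps and backward from the splitting cusps, until this leaf meets $J$. The slits are disjoint since there is no connection, so they do not change the topology of $N'$. We are left with bands going from $J$ to $J$. There are $2k$ of them, because their cores form a basis of $H_1(N',\Z)$. Thus the return map to $J$ is a minimal exchange of $2k$ intervals, whose lengths are the coordinates of $w$ in this basis. Its permutation $\pi$ is irreducible, and its suspensions have genus $k$.

The same slits can be made for all weights in an open cone around $w$. In this cone, an integer weight gives a single curve with multiplicity one exactly when the interval exchange permutes the unit subintervals of $J$ cyclically. By Corollary \ref{cyclic} such weights have a density $p(\pi)>0$ in the cone. This defines $p$ on an open set which contains all totally irrational weights, and proves the formula when $B$ lies in one of the cones.

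In general, $B$ is the disjoint union of finitely many Jordan measurable sets, each contained in one of the cones, and of a Jordan measurable set of arbitrarily small volume $v$. The latter contributes at most $vT^{2k}+o(T^{2k})$.
\qed

\section{Proof of the main theorem}\label{sec_main}
\subsection{Uniqueness of minimizers}
\begin{lemma}\label{unique}
The first two statements of Theorem \ref{structure} hold, and $s_X(h)$ is continuous in $(X,h)\in\Reg\times H_1(M,\R)$.
\end{lemma}
\proof
The only minimizer of the zero class is the zero measure. Let $\mu,\mu'$ be two minimizers of $h\neq0$. By Proposition \ref{classical} the union of their supports is a calibrated lamination. A track of this lamination carries both $\mu$ and $\mu'$. Their weights have the same image in $H_1(M,\R)$, so they are equal by Lemma \ref{injective}, and $\mu=\mu'$. By the same lemma the weights are integers if $h$ is an integer class.

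The stable norm is continuous in $(X,h)$, so a weak$^*$ limit of minimizers is a minimizer. Together with uniqueness, this gives the continuity of $s_X(h)$.

For an integer class $h$, the map $X\mapsto s_X(h)$ takes values in the discrete set of oriented multicurves with integer multiplicities. Therefore it is constant on each component of $\Reg$. This extends to all $h$ by homogeneity and continuity.
\qed

\subsection{Finitely many cones}
We fix $X\in\Reg$, and write $s$ for $s_X$. The next lemma completes the proof of Theorem \ref{structure}.

\begin{lemma}\label{fan}
There is a finite family of rational hyperplanes in $H_1(M,\R)$ with the following property. For each component $\sigma$ of their complement, there is a track $\tau$ of a calibrated lamination such that
\begin{itemize}
\item $\tau$ has a positive weight
\item $H_1(\tau,\Z)\to H_1(M,\Z)$ is an isomorphism
\item under this identification $\bar\sigma\subset W(\tau)$, and $s=\mu_\tau$ on $\bar\sigma$.
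\end{itemize}
\end{lemma}
\proof
Let $\mathcal K$ be the closure, for the Hausdorff distance in the unit tangent bundle, of the set of supports of non-zero minimizers. It is a compact set of calibrated laminations. Choose a track for each $\lambda\in\mathcal K$. Any minimizer whose support is close enough to $\lambda$ is carried by this track, and runs over all its branches. So the track has a positive weight. By compactness, finitely many of these tracks, say $\tau_1,\ldots,\tau_r$, carry all minimizers.

By Lemma \ref{injective} we may view $W(\tau_i)$ as a rational polyhedral cone $C_i$ in $H_1(M,\R)$, and $\mu_{\tau_i}$ as a map $s_i$ defined on $C_i$. For each $h$ there is an $i$ such that $h\in C_i$ and $s(h)=s_i(h)$.

Let $\alpha_1,\ldots,\alpha_q$ be a finite set of curves as in (T3). Choose the hyperplanes so that for each component $\sigma$ of their complement
\begin{itemize}
\item each $C_i$ contains $\sigma$ or is disjoint from it
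\item if $\sigma\subset C_i$, the intersection numbers of $s_i(h)$ with the $\alpha_j$ are linear functions of $h\in\sigma$
\item the difference of two of these functions vanishes everywhere or nowhere on $\sigma$.
\end{itemize}
For each $i$ such that $\sigma\subset C_i$, let $D_i$ be the set of $h\in\sigma$ for which $s(h)$ and $s_i(h)$ agree as unoriented measured laminations. The sets $D_i$ cover $\sigma$, and they are closed in $\sigma$ by Lemma \ref{unique}. By our choice of hyperplanes, any two of them are equal or disjoint. Since $\sigma$ is connected, $D_i=\sigma$ for some $i$.

For this $i$ and any $h\in\sigma$, $s_i(h)$ has class $h$ and length $\|h\|_X$, so it equals $s(h)$. This extends to $\bar\sigma$ by continuity. Finally $C_i$ has non-empty interior, so $H_1(\tau_i,\Z)$ has rank $2g$, and Lemma \ref{injective} gives the isomorphism.
\qed

\subsection{Proof of Theorem \ref{principal}}\label{count}
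Openness is Lemma \ref{open}, the dimension bound is Proposition \ref{small}, and the last statement is Proposition \ref{each}. Here we prove the two remaining statements.

Take $\sigma$ and $\tau$ as in Lemma \ref{fan}. Let $\tau^1,\ldots,\tau^m$ be the components of $\tau$, and set $V_j:=H_1(\tau^j,\R)$. Then
\[
H_1(M,\R)=V_1\oplus\cdots\oplus V_m,
\]
and the same decomposition holds over $\Z$. The $\tau^j$ are disjoint, so the $V_j$ are pairwise orthogonal for the intersection form. Hence each $\tau^j$ is symplectic, and in particular $V_j$ has even dimension.

Let $K_j$ be the projection of $\bar\sigma$ to $V_j$. It is a polyhedral cone, contained in $W(\tau^j)$, with non-empty interior in $V_j$. For $w\in K_j$ the lamination $\mu_{\tau^j}(w)$ is part of a minimizer. So it is calibrated, and
\begin{equation}\label{onK}
s(w)=\mu_{\tau^j}(w)\quad\mbox{for all } w\in K_j.
\end{equation}
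Let $\mathcal F$ be the finite family of all the cones $K_j$, for all $\sigma$. We define $2k(X)$ as the largest dimension of a cone of $\mathcal F$, and write $k$ for $k(X)$.

Let $\gamma$ be a minimizing closed geodesic. Its class lies in some $\bar\sigma$, and $\gamma=s([\gamma])$ is carried by a single component $\tau^j$, so $[\gamma]\in K_j$. Therefore $N_X(T)$ is the number of integer classes $h$ in the union of $\mathcal F$ such that $\|h\|_X\leq T$ and $s(h)$ is a single curve with multiplicity one.

The cones of dimension less than $2k$ contribute $O(T^{2k-1})$. So does the intersection of two cones of dimension $2k$ which span different subspaces. Subdividing the cones which span the same subspace, we are left with finitely many polyhedral cones $K'_a$ of dimension $2k$, each contained in a cone of $\mathcal F$, whose pairwise intersections have smaller dimension. By (\ref{onK}) we may apply Lemma \ref{density} to the bounded convex sets $\{h\in K'_a\co\|h\|_X\leq1\}$. Denoting by $p_a$ the corresponding densities, we get $N_X(T)\sim C(X)T^{2k}$, where
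\begin{equation}\label{constant}
C(X)=\sum_a\int_{\{h\in K'_a\co\|h\|_X\leq1\}}p_a(h)\,dh>0.
\end{equation}
When $X$ moves in a component of $\Reg$ the map $s_X$ does not change. So we may keep the same cones and densities, and only the norm varies in (\ref{constant}). Thus $k$ is constant and $C$ is continuous on the component.
\qed

\begin{remark}\label{meaning}
Call rank of an oriented measured lamination the dimension of the smallest rational subspace which contains its homology class. A totally irrational class $h$ lies in some $\sigma$, and its projections to the $V_j$ are totally irrational. By Lemma \ref{density}, $s(h)$ has exactly one connected component on each $\tau^j$, and this component has rank $\dim V_j$. So $2k(X)$ is the largest rank of a connected component of $s_X(h)$, over all totally irrational $h$.
\end{remark}

The following consequence contrasts with the flats found in \cite{gafa} at all rational points.

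\begin{corollary}
If $X$ is regular and $k(X)=g$, then the unit sphere of the stable norm has a non-empty open subset in which almost every point is an extreme point of the unit ball.
\end{corollary}
\proof
There is a cone $\sigma$ whose track is connected. By the proof of Lemma \ref{density} and the theorem of Masur and Veech (\cite{Masur}, \cite{Veech}), the support of $s(h)$ is uniquely ergodic for almost every $h\in\sigma$. Take such an $h$, and assume $h=h_1+h_2$ with $\|h\|_X=\|h_1\|_X+\|h_2\|_X$. Then $s(h_1)+s(h_2)$ is a minimizer of $h$, so it equals $s(h)$. Hence $s(h_1)$ and $s(h_2)$ are multiples of $s(h)$, and $h_1,h_2$ are multiples of $h$.
\qed

\section{Examples}\label{sec_examples}
\begin{proposition}\label{each}
For each $k\in\{1,\ldots,g\}$ there is a regular metric $X$ such that $k(X)=k$.
\end{proposition}
We first build a surface with a calibrated closed geodesic $\gamma$ and $2k-1$ calibrated orbits homoclinic to $\gamma$. Then, as in \cite{source}, we push $[\gamma]$ in a transverse direction and look at the limit of the minimizers. The remaining handles are kept apart by long necks, as in \cite{MP}.

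\subsection{Necks}
\begin{lemma}\label{neck}
There exists $\ell_0>0$ such that, on any closed hyperbolic surface, no minimizer meets a separating simple closed geodesic $\delta$ of length less than $\ell_0$.
\end{lemma}
\proof
Since $\delta$ is homologous to zero, it is not calibrated, so it is not a leaf. Consider two points where a minimizer crosses $\delta$. Lift them to points of one lift of $\delta$, at distance less than $\ell_0$. By the Graph Theorem the lifted leaves through these points are disjoint, and have nearby tangent vectors if $\ell_0$ is small. So the strip between them lies on the left of one and on the right of the other, and $\delta$ crosses both in the same direction. Thus all crossings have the same sign. The algebraic intersection with $\delta$ is zero, so there is no crossing.
\qed

\subsection{A surface with many homoclinic orbits}
Set $n:=2k-1$. We start with a hyperbolic surface $P$ bounded by $2n$ complete geodesics $e_1,\ldots,e_{2n}$, numbered cyclically, any two consecutive ones forming a spike.
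\begin{itemize}
\item If $k=g$, $P$ is the regular ideal polygon with $2n$ sides.
\item If $k<g$, we take an annulus with a rotational symmetry of order $2n$, bounded by the $e_j$ on one side, and by a short closed geodesic $\delta$ on the other. Along $\delta$ we glue a compact surface of genus $g-k$, which contains $g-k$ disjoint one-holed tori with geodesic boundaries. These boundaries and $\delta$ are chosen shorter than $\ell_0$.
\end{itemize}
Call midpoint of $e_j$ the foot of the perpendicular from the center of the polygon, or from $\delta$. In each spike draw the horocyclic arc which joins the midpoints of the two sides. These arcs cut off $2n$ neighborhoods of the spikes, with disjoint interiors (and disjoint from $\delta$, if $\delta$ is short enough).

Label the spikes alternately positive and negative. Define $u_P$ as the distance to the horocyclic arc in the neighborhood of a positive spike, minus this distance in the neighborhood of a negative spike, and zero elsewhere. Its level sets in the spikes form the horocyclic foliation used by Thurston in \cite{Stretch}. The function $u_P$ is $1$-Lipschitz, and restricts to an arclength parameter on each side. We orient the sides accordingly.

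Glue $e_j$ to $e_{j+n}$ by an isometry which respects these orientations. Since $n$ is odd, the result is orientable, it has genus $g-1$, and it has two ends. One end is made of all the positive spikes, the other of all the negative spikes. The form $du_P$ descends to a closed form, which is locally the differential of a $1$-Lipschitz function. Its periods around the two ends, oriented as boundaries, are opposite. Sliding one of the gluings changes these periods, so we may assume they are not zero.

Then the metric completion adds a closed geodesic at each end, around which the sides spiral, and whose length is the absolute value of the period (\cite{Notes}, Chapter 3). Near a lift of this geodesic our form is, up to sign, the differential of the Busemann function of one of its endpoints. So it extends to the geodesic as an arclength form. Since the periods are opposite, we may glue the two geodesics so that the forms match and the result is orientable.

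We obtain a closed hyperbolic surface $X_0$ of genus $g$, with a closed geodesic $\gamma$ and a calibration $u$, whose class we denote by $c$. The union $\lambda$ of $\gamma$ and $e_1,\ldots,e_n$ is calibrated by $u$.

\emph{No other geodesic is calibrated by $u$.} Indeed such a geodesic cannot cross $\lambda$, so it lies in the interior of $P$. It must enter the neighborhood of some spike, and be orthogonal to the horocycles there. Then in one direction it crosses the horocyclic arc and enters the region where $u_P$ vanishes, which is impossible.

Let $S$ be the subsurface of genus $k$ bounded by $\delta$ which contains $\lambda$, or $S:=M$ if $k=g$. Set $V:=H_1(S,\R)$. A track $\tau$ of $\lambda$ is connected and symplectic, and $H_1(\tau,\R)=V$. For $j=1,\ldots,n$ let $\beta_j$ be a loop made of a long segment of $e_j$, closed up by a short arc across $\gamma$. The classes $[\gamma],[\beta_1],\ldots,[\beta_n]$ form a basis of $V$, and their sum is a positive weight on $\tau$. Lengthening the segment by $q$ turns at both ends, so that the closing arc shrinks to a point, we see that
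\begin{equation}\label{loops}
\|[\beta_j]+2q[\gamma]\|_{X_0}\leq\langle c,[\beta_j]\rangle+2q\,\ell_{X_0}(\gamma)+o(1)\quad\mbox{as } q\to\infty.
\end{equation}

\subsection{Proof of Proposition \ref{each}}
Set $\ell:=\ell_{X_0}(\gamma)$ and $h':=[\beta_1]+\cdots+[\beta_n]$. The set $\Reg$ is dense by Proposition \ref{small}. So we may take
\begin{itemize}
\item regular metrics $X_m\to X_0$, such that $X_m$ is $(1+m^{-2})$-bi-Lipschitz to $X_0$
\item classes $h'_m\to h'$, such that $h_m:=m[\gamma]+h'_m$ is totally irrational in $H_1(M,\R)$
\item calibrations $u_m$ for $X_m$, of class $c_m$, such that $\langle c_m,h_m\rangle=\|h_m\|_{X_m}$.
\end{itemize}
By Lemma \ref{neck}, for large $m$, each connected component of a minimizer of $X_m$ lies in a subsurface of genus at most $k$ bounded by separating curves. So $k(X_m)\leq k$ by Remark \ref{meaning}.

Let $\mu_m$ be the part of $s_{X_m}(h_m)$ which lies in $S$, the boundary of $S$ being straightened for $X_m$. Its class is the projection of $h_m$ to $V$ along $V^\perp$, so it is totally irrational in $V$. After adding constants and extracting a subsequence, $u_m$ converges to a calibration $u_\infty$ of $X_0$, of class $c_\infty$. We may also assume that the supports of the $\mu_m$ converge to a lamination $\lambda_\infty\subset S$, calibrated by $u_\infty$.

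\textbf{Step 1: $c_\infty$ and $c$ agree on $V$.}
We have
\[
m\langle c_m,[\gamma]\rangle+\langle c_m,h'_m\rangle\geq\|h_m\|_{X_0}-O(1/m)\geq m\ell+\langle c,h'_m\rangle-O(1/m),
\]
and $\langle c_m,[\gamma]\rangle\leq(1+m^{-2})\ell$. Hence
\[
\langle c_\infty,[\gamma]\rangle=\ell\quad\mbox{and}\quad\langle c_\infty,h'\rangle\geq\langle c,h'\rangle.
\]
The equality and (\ref{loops}) give $\langle c_\infty,[\beta_j]\rangle\leq\langle c,[\beta_j]\rangle$ for each $j$. Since $h'$ is the sum of the $[\beta_j]$, all these inequalities are equalities.

\textbf{Step 2: $\lambda_\infty\subset\lambda$.}
By Step 1, $u-u_\infty$ descends to a continuous function $f$ on $S$. Both $u$ and $u_\infty$ calibrate $\gamma$, so $f$ is constant on $\gamma$. Along $e_j$, which is calibrated by $u$, the function $f$ is non-decreasing, and has the same limit at both ends. So it is constant, and $u_\infty$ calibrates $\lambda$.

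By the Graph Theorem no leaf of $\lambda_\infty$ crosses $\lambda$. Assume some leaf $e$ of $\lambda_\infty$ is not in $\lambda$. Then $e$ lies in the polygon, or in the annulus between $\delta$ and the sides. It cannot be equal or asymptotic to $\delta$, since $\delta$ is not calibrated. So both ends of $e$ go out spikes, and are asymptotic to $\gamma$. Along $e$ the function $f$ is non-increasing, with the same limit at both ends, so it is constant. Thus $e$ is calibrated by $u$, which we have ruled out.

\textbf{Step 3.}
By Step 2 and (T2), $\mu_m$ is carried by $\tau$ for large $m$, with a totally irrational weight. By Lemma \ref{density} it is connected. So it is a component of $s_{X_m}(h_m)$ of rank $2k$, and $k(X_m)\geq k$ by Remark \ref{meaning}.
\qed

\appendix
\section{The set of irregular metrics}\label{app_irregular}
\begin{proposition}\label{small}
The set $\Teich\setminus\Reg$ has Hausdorff dimension at most $6g-7$.
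\end{proposition}
We show that each irregular metric lies on a hypersurface, taken from a zero-dimensional family. The scarcity of simple geodesics is put to a similar use in \cite{Stretch}. Nothing from Sections \ref{sec_main} and \ref{sec_examples} is needed here.

\subsection{Residues}
Let $\lambda$ be an oriented geodesic lamination and let $P$ be a component of $M\setminus\lambda$. The boundary of the completion of $P$ consists of finitely many closed geodesics and finitely many crowns, that is, cycles of sides joined by spikes. Give a boundary leaf the sign $+$ if $P$ lies on its left, and the sign $-$ otherwise. The two sides of a spike point in the same direction, so they have opposite signs.

Truncate each spike along a horocyclic arc, and let $R_P(X)$ be the sum of the signed lengths of the truncated boundary leaves. It does not depend on the truncation. For a single crown this is the metric residue of \cite{Gupta}. Straightening $\lambda$ for the other metrics, we view $R_P$ as a function on $\Teich$.

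\begin{lemma}\label{stokes}
If $\lambda$ is calibrated for $X$, then $R_P(X)=0$.
\end{lemma}
\proof
The boundary of the truncated region is homologous to zero, so the integral of $du$ over it vanishes. The leaves contribute $R_P(X)$. The horocyclic arcs contribute at most their total length, which is as small as we please.
\qed

\begin{lemma}\label{submersion}
If $M\setminus\lambda$ is disconnected, then $R_P$ has no critical point on $\Teich$.
\end{lemma}
\proof
Let $\lambda'$ be a maximal geodesic lamination containing $\lambda$. A transverse cocycle for $\lambda'$ is a finitely additive real function on unoriented transverse arcs, invariant under homotopies which respect $\lambda'$. These cocycles form a vector space $\mathcal H$, endowed with Thurston's intersection form $\omega$. We use the following results.
\begin{itemize}
\item The shearing cocycle $Y\mapsto\sigma_Y$ is a diffeomorphism from $\Teich$ onto an open subset of $\mathcal H$, and $\omega$ is non-degenerate (\cite{Bonahon}, \cite{SB}).
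\item The length of $\alpha\in\mathcal H$ for the metric $Y$ equals $\omega(\alpha,\sigma_Y)$ (\cite{Bonahon}).
\end{itemize}
So it is enough to show that $R_P$ is the length of a non-zero cocycle.

If a transverse arc $\kappa$ goes from $x$ to $y$, and crosses the leaves of $\lambda$ from right to left only, set $\alpha(\kappa):=\mathbf 1_P(y)-\mathbf 1_P(x)$. Any transverse arc is a finite union of such arcs, suitably oriented, so this defines an element $\alpha$ of $\mathcal H$. Subdividing an arc which joins $P$ to another component of $M\setminus\lambda$, we see that $\alpha\neq0$.

The length of $\alpha$ is computed by cutting $\lambda$ into flow boxes. Take a box with transversal $\kappa$ as above, and let $\phi(z)$ be the length of the plaque through $z\in\kappa\cap\lambda$. Let $z_-$ and $z_+$ be the first and last points of $\kappa\cap\lambda$. By the gap formula of \cite{Bonahon}, and since $\kappa\cap\lambda$ has measure zero, the box contributes
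\[
\mathbf 1_P(y)\phi(z_+)-\mathbf 1_P(x)\phi(z_-)+\sum_{]a,b[\,\subset P}\left(\phi(a)-\phi(b)\right),
\]
where $]a,b[$ ranges over the gaps of $\kappa\cap\lambda$. This is the signed length of the part of $\partial P$ which lies in the box. Summing over the boxes we get $R_P$.
\qed

\subsection{Proof of Proposition \ref{small}}
Fix a reference metric, with circle at infinity $S^1$. For $\xi\in S^1$ and $Y\in\Teich$, let $\xi^Y$ be the corresponding point at infinity for $Y$, in the disk model, with three points normalized. The point $\xi^Y$ is H\"older continuous in $\xi$, locally uniformly in $Y$. It is analytic in $Y$, and its derivatives in $Y$ are continuous in $(\xi,Y)$ (\cite{AB}).

Lift the vertices of a crown to consecutive points $\xi_1,\ldots,\xi_{2n},\xi_{2n+1}=a\xi_1$, with $a\in\pi_1(M)$, possibly trivial. Let $a_Y$ be the M\"obius transformation by which $a$ acts for $Y$. Up to sign, the contribution of the crown to $R_P(Y)$ is
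\[
\sum_{j=1}^{2n}(-1)^j\log|\xi_j^Y-\xi_{j+1}^Y|^2-\log|a_Y'(\xi_1^Y)|.
\]
A closed boundary leaf contributes plus or minus its length. So there is a countable family of functions $R(\xi,Y)$, with $\xi$ in an open subset of some $(S^1)^q$, such that each $R_P$ is of the form $R(\xi,\cdot)$. These functions are locally H\"older in $\xi$, and $d_YR$ is continuous. The coordinates of the relevant $\xi$ are endpoints of lifts of simple complete geodesics.

By \cite{BS}, the endpoints of those lifts which meet a given compact set are covered, for each $t\geq1$, by a number of intervals polynomial in $t$, each of length $e^{-t}$. Thus the relevant $\xi$ lie in a countable union of sets $Z$, each of which is covered by polynomially many balls of radius $e^{-t}$.

Fix $R$ and $Z$, and set
\[
E:=\{(\xi,Y)\co\xi\in Z,\ R(\xi,Y)=0,\ d_YR(\xi,Y)\neq0\}.
\]
By Lemmas \ref{stokes} and \ref{submersion}, the projections to $\Teich$ of the countably many sets $E$ cover $\Teich\setminus\Reg$. Near a point of $E$, in suitable coordinates $Y=(y_1,y')$, the equation $R=0$ reads $y_1=G(\xi,y')$. Here $G$ is Lipschitz in $y'$, and H\"older in $\xi$ with some exponent $\theta>0$. So the projection of a neighborhood of this point in $E$ lies within $O(e^{-\theta t})$ of a union of uniformly Lipschitz hypersurfaces, whose number is polynomial in $t$. Hence it has dimension at most $6g-7$. Countably many such neighborhoods cover $E$, and the proposition follows.
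\qed

\section{Interval exchanges with integer lengths}\label{app_iet}
Let $\pi$ be an irreducible permutation of $2k$ letters whose suspensions have genus $k$. When $k\geq2$ they are Abelian differentials with a single zero. For a vector $w$ of positive integer lengths, the interval exchange $(\pi,w)$ is periodic, and the vertical foliation of a suspension splits into maximal cylinders, whose number only depends on $(\pi,w)$. The next theorem is the form for interval exchanges of the equidistribution of one-cylinder square-tiled surfaces (\cite{DGZZ1}, \cite{DGZZ2}).

\begin{theorem}[Delecroix, Goujard, Zograf, Zorich]\label{dgzz}
Assume $k\geq2$. There exists $p_1(\pi)>0$ such that for any bounded Jordan measurable set $B\subset\R_{>0}^{2k}$, the number of integer vectors $w\in TB$ for which $(\pi,w)$ has one cylinder is
\[
p_1(\pi)\vol(B)\,T^{2k}+o(T^{2k}).
\]
\end{theorem}
The number $p_1(\pi)$ is the share of one-cylinder square-tiled surfaces in the Masur--Veech volume of the component of the stratum associated with $\pi$. When $k=1$ the exchange is a rotation, and the statement holds with $p_1=1$.

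\begin{corollary}\label{cyclic}
For any $k\geq1$, the number of integer vectors $w\in TB$ for which $(\pi,w)$ permutes the unit subintervals cyclically is $p(\pi)\vol(B)T^{2k}+o(T^{2k})$, where $p(\pi):=p_1(\pi)/\zeta(2k)$.
\end{corollary}
\proof
Call this number $A(T)$, and call $A_1(T)$ the number in Theorem \ref{dgzz}. An integer vector gives one cylinder, of width $j$, exactly when it is $j$ times a vector which gives a cyclic permutation. So $A_1(T)=\sum_{j\geq1}A(T/j)$. Since $A_1(T)=O(T^{2k})$ for all $T>0$, M\"obius inversion and dominated convergence give the result.
\qed

\end{document}
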